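\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{introtheorem}{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
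\newcommand{\cT}{\mathcal T}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\bGW}{\mathbf{GW}}
\newcommand{\Kalg}{K^{\mathrm{alg}}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Cof}{\mathrm{Cof}}
\newcommand{\CoFr}{\mathrm{CoFr}}
\newcommand{\Cosp}{\mathrm{Cosp}}
\newcommand{\Env}{\mathrm{Env}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}

\title[Definite forms and group $C^*$-algebras]{Hermitian $K$-theory of definite forms and the $K$-theory of group $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $K$-theory of positive definite unimodular forms over every bounded ring with involution in which some integer greater than one is invertible. This class contains the complex group rings of all groups. The answer is the connective fibre of a map from Grothendieck--Witt theory to the topological $K$-theory of the enveloping $C^*$-algebra.

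For a group $G$ of finite cohomological dimension satisfying the Farrell--Jones conjecture, we deduce that the maximal Baum--Connes assembly map is an isomorphism if and only if an algebraic assembly map, built from the discrete group of unitary matrices over $\C[G]$, is an isomorphism in large degrees. Kazhdan projections then produce exotic unitary matrices. For a torsion-free subgroup $G$ of finite index in $SL_3(\Z)$, the abelianization of $U_\infty(\C[G])$ has a subgroup of infinite rank which vanishes in both algebraic and hermitian $K_1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hermitian $K$-theory studies unimodular forms over a ring with involution, together with their automorphism groups. Its structure theory is now well developed, from the work of Karoubi \cite{Ka} and Schlichting \cite{Sch} to the $\infty$-categorical frameworks of Calm\`es et al.\ \cite{CDH2,CDH4} and Heine--Spitzweck--Verdugo \cite{HSV}. This theory rests on isotropic subobjects, which enter the hermitian $S_\bullet$-construction, the additivity theorem and the comparison with $L$-theory.

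A positive definite form has no isotropic subobjects, so these tools do not apply to it. Yet the automorphism groups of the simplest such forms are the basic groups
\[
U_n(R)=\{u\in GL_n(R) : u^*u=1\}.
\]
For $R=\C[G]$ they consist of the $G$-invariant unitary operators on $\ell^2(G)^n$ given by finitely supported matrices. We show that the stable homology of these discrete groups is governed by hermitian $K$-theory and one further invariant. This invariant is analytic: it is the $K$-theory of the enveloping $C^*$-algebra of $R$.

\subsection{Genuine dualities without additive inverses}

In \cite[\S5]{HSV} a genuine duality is called preadditive when, roughly, the forms on each object make up a commutative monoid. It is called additive when this monoid is a group. Real $K$-theory is constructed there in the additive case. Sums of hermitian squares give a natural preadditive example, and passing to their differences makes it additive.

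\begin{center}
\begin{tabular}{|l|l|l|}
\hline
 & Definite & Indefinite\\ \hline
Forms on a module $M$ & sums of squares $\Sigma(M)$ & $\Lambda(M)=\Sigma(M)-\Sigma(M)$\\ \hline
Genuine duality & preadditive & additive\\ \hline
Group completion & $\GW^+(R)$ & $\GW(R)$\\ \hline
\end{tabular}
\end{center}

The last row refers to the groupoids of unimodular forms. If $2$ is invertible, then $\Lambda(M)$ consists of all hermitian forms and $\GW(R)$ is the usual connective Grothendieck--Witt spectrum. Our first theorem computes the difference between the two columns.

\subsection{The inertia theorem}

A ring with involution $R$ is \emph{bounded} if for each $a\in R$ there is an integer $N$ such that $N-a^*a$ is a sum of hermitian squares. It then has an enveloping real $C^*$-algebra $A=C^*(R)$. Over $A$ every unimodular form splits into a positive and a negative part. Taking the negative part defines a map $\nu$ from $\GW(R)$ to the connective topological $K$-theory spectrum $k(A)$. The following statement extends Sylvester's law of inertia to all degrees.

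\begin{introtheorem}[Theorem \ref{thm:inertia}]\label{A}
Let $R$ be a bounded ring with involution in which some integer $m\geq2$ is invertible. Then $\GW^+(R)$ is the connective cover of the fibre of
\[
\nu\colon \GW(R)\longrightarrow k(C^*(R)).
\]
In particular there is a long exact sequence
\[
\cdots\to \Ktop_{n+1}(C^*(R))\to \GW^+_n(R)\to \GW_n(R)\to \Ktop_n(C^*(R))\to\cdots
\]
ending with $\GW_0(R)\to\Ktop_0(C^*(R))$. For $n\geq1$ we have $\GW^+_n(R)=\pi_nBU_\infty(R)^+$.
\end{introtheorem}

No commutativity, regularity or stable range condition is imposed, and $R$ need not be closed under any functional calculus. The theorem follows from an unstable statement, which recovers topological unitary groups from a discrete category.

\begin{introtheorem}[Corollary \ref{cor:unstable}]\label{B}
Let $R$ be as above. Let $\cC$ be the category of unimodular forms over $R$ and isometric embeddings with positive definite complement. The negative part identifies the classifying space $|\cC|$ with a union of components of $\coprod_P BU(P)$. Here $P$ runs through the isomorphism classes of finitely generated projective Hilbert $C^*(R)$-modules, and $U(P)$ has the norm topology.
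\end{introtheorem}

\subsection{Group rings}

The enveloping algebra of $\C[G]$ is the maximal group $C^*$-algebra $C^*G$. Define the \emph{unitary Whitehead groups} $\Wh^+_n(G)$ as the homotopy groups of the cofibre of the assembly map $BG_+\wedge\GW^+(\C)\to\GW^+(\C[G])$. Their definition involves no completion. For instance,
\[
\Wh_1^+(G)=U_\infty(\C[G])^{\ab}/(U(1)\times G^{\ab}).
\]
Write $\mu_n\colon \KU_n(BG)\to \Ktop_n(C^*G)$ for the maximal Baum--Connes assembly map.

\begin{introtheorem}[Corollary \ref{cor:BC}]\label{C}
Let $G$ be a group which has a $d$-dimensional model for $BG$ and satisfies the Farrell--Jones conjecture in $K$- and $L$-theory. For $n\geq\max(0,d-3)$ there is an exact sequence
\[
0\to\coker\mu_{n+1}\to \Wh_n^+(G)\to\ker\mu_n\to0 .
\]
Hence $\mu_*$ is an isomorphism if and only if $\Wh^+_n(G)$ vanishes for two consecutive $n$ in this range.
\end{introtheorem}

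For $K$-amenable groups among these, this is an algebraic reformulation of the Baum--Connes conjecture. In general our method sees the maximal completion and not the reduced one. The algebraic and hermitian Whitehead groups of $\C[G]$ all vanish for the groups in Theorem \ref{C}, but the unitary ones detect property (T).

\begin{introtheorem}[Theorem \ref{thm:T}]\label{D}
Let $G$ be an infinite, torsion-free, residually finite group with property (T) which satisfies the Farrell--Jones conjecture in $K$- and $L$-theory. For every odd $n\geq1$ the kernel of $\GW^+_n(\C[G])\to\GW_n(\C[G])$ has infinite rank. Moreover $\Wh_1^+(G)$ has infinite rank.
\end{introtheorem}

The hypotheses are known for torsion-free subgroups of finite index in $SL_r(\Z)$, $r\geq3$. Over the group ring of such a group there are therefore unitary matrices which are stably products of elementary matrices, but which have no nonzero power that is stably a product of constant unitary matrices, unitary monomial matrices and commutators of unitary matrices.

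\subsection*{Relation to other work}

Attaching vector bundles to forms over group rings goes back to Gelfand--Mishchenko \cite{GM}. Karoubi \cite{Ka} showed that the topological hermitian $K$-theory of a $C^*$-algebra is two copies of its topological $K$-theory. Land--Nikolaus \cite{LN} and Land--Nikolaus--Schlichting \cite{LNS} compare $K$- and $L$-theory of $C^*$-algebras, and the Baum--Connes and Farrell--Jones assembly maps. The map $\nu$ is thus not new; our contribution is the identification of its fibre.

The homology of compact classical groups made discrete was studied by Sah \cite{Sah}, using complexes of configurations. The closest precursor of Theorem \ref{B} is the theorem of B\"okstedt--Brun--Dupont \cite{BBD} that $O(n)$ and the isometry group of hyperbolic $n$-space, both made discrete, have the same homology in degrees below $n$. Its stable form corresponds to the case $R=P=\R$. Collinet \cite{Co} proved homological stability for unitary groups over $S$-arithmetic rings.

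The idea of comparing unimodular forms with possibly degenerate ones comes from Djament--Vespa \cite{DV} and Djament \cite{Dj}, who use it for homology with polynomial coefficients. Contractions between indefinite inner product spaces are classical in operator theory. Proposition \ref{prop:pos} is a variant of the archimedean Positivstellensatz; see \cite{Ci}.

\subsection{Outline}
\textbf{Part \ref{part1}} sets up forms (Section \ref{sec:forms}) and their negative parts (Section \ref{sec:neg}). \textbf{Part \ref{part2}} proves Theorems \ref{A} and \ref{B}. Section \ref{sec:regular} computes the homotopy type of a category of forms which become unimodular only over the completion, and Section \ref{sec:env} passes from these to unimodular forms. \textbf{Part \ref{part3}} treats complex algebras (Section \ref{sec:complex}) and proves Theorems \ref{C} and \ref{D} (Section \ref{sec:groups}). \textbf{Appendix \ref{app}} proves the Positivstellensatz in the generality we need.

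\part{Forms and their negative parts}\label{part1}

\section{Forms over bounded rings}\label{sec:forms}

In this section we define the two spectra to be compared. Throughout, $R$ is a unital ring with involution in which a fixed integer $m\geq2$ is invertible. We put $\DD=\Z[1/m]$, a dense subring of $\R$. Modules are finitely generated projective right modules. A $C^*$-algebra is a unital real $C^*$-algebra, possibly zero. A category is called contractible if its classifying space is.

\subsection{Forms}
Sesquilinear pairings are conjugate-linear in the first variable, and $b^\dagger(x,y)=b(y,x)^*$. The module $R^n$ carries the standard pairing $1_n$.

\begin{definition}
For a module $M$, let $\Sigma(M)$ be the monoid of pairings $f^*1_n$ with $n\geq 0$ and $f\colon M\to R^n$ linear. Let $\Lambda(M)$ be the group of hermitian pairings which it generates. A \emph{form} is a module $V$ with an element $h_V\in\Lambda(V)$. It is \emph{unimodular} if $h_V$ identifies $V$ with its dual. An \emph{isometry} $f\colon V\to W$ is a linear map, not necessarily bijective, with $f^*h_W=h_V$.
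\end{definition}

\begin{remark}\label{rem:blocks}
The monoid $\Sigma(M)$ is stable under multiplication by positive elements of $\DD$. Every sesquilinear pairing $b$ on $M$ can be written as $1_n(f-,g-)$, so
\[
b+b^\dagger=(f+g)^*1_n-f^*1_n-g^*1_n\in\Lambda(M).
\]
Consequently a hermitian pairing on a direct sum lies in $\Lambda$ as soon as its diagonal blocks do. If $2$ is invertible, every hermitian pairing lies in $\Lambda$.
\end{remark}

Over a $C^*$-algebra $A$ every module admits a Hilbert module structure, and a hermitian pairing $H$ is then a self-adjoint operator. We write $H\geq0$ if this operator is positive, and $H>0$ if it is positive and invertible. Neither condition depends on the Hilbert structure.

\begin{notation}
Given a $*$-homomorphism $R\to A$, we write $V_A$ for base change. Inequalities between pairings over $R$ are always meant after base change to $A$.
\end{notation}

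Every $R$-module carries a form $\theta>0$, obtained by restricting $1_n$ to a summand. If $R$ has dense image in $A$, then sesquilinear pairings over $R$ are dense in those over $A$. By Remark \ref{rem:blocks}, $\Lambda(M)$ is then dense in the hermitian pairings on $M_A$.

\subsection{Bounded rings}

\begin{definition}
The ring $R$ is \emph{bounded} if for each $a\in R$ there is an integer $N$ with $N-a^*a\in\Sigma(R)$. In this case $C^*(R)$ is the Hausdorff completion of $R$ for the seminorm $\sup_\pi\|\pi(a)\|$, where $\pi$ runs through the unital $*$-representations of $R$ on real Hilbert spaces.
\end{definition}

\begin{example}
The elements $a$ satisfying the condition form a subring, by the identities
\begin{gather*}
(a+b)^*(a+b)+(a-b)^*(a-b)=2a^*a+2b^*b,\\
NN'-b^*a^*ab=b^*(N-a^*a)b+N(N'-b^*b).
\end{gather*}
So group rings over $\DD$, $\Q$, $\R$ or $\C$ are bounded, where $g^*=g^{-1}$ and $\C$ carries complex conjugation. We have $C^*(\C[G])=C^*G$.
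\end{example}

Boundedness enters the proof of Theorem \ref{A} only through the next result. Its proof is deferred to Appendix \ref{app}.

\begin{proposition}\label{prop:pos}
Let $R$ be bounded and $A=C^*(R)$. Every form $V$ with $h_V>0$ admits a split injective isometry to $(R^r,1_r)$ for some $r$.
\end{proposition}

\begin{definition}
Let $R$ be bounded. Let $\cG$ be the groupoid of unimodular forms, symmetric monoidal under orthogonal sum. Let $\cP\subset\cG$ be the full subgroupoid of those with $h_V>0$. The connective spectra $\GW(R)$ and $\GW^+(R)$ are the group completions of $\cG$ and $\cP$.
\end{definition}

By Proposition \ref{prop:pos}, the objects of $\cP$ are the orthogonal summands of the standard forms. Equivalently, they are the unimodular forms lying in $\Sigma$. The group completion theorem therefore identifies the identity component of $\Omega^\infty\GW^+(R)$ with $BU_\infty(R)^+$. In particular $\GW_1^+(R)=U_\infty(R)^{\ab}$.

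\section{Negative parts}\label{sec:neg}

Fix a $C^*$-algebra $A$. The goal of this section is to make the negative part of a form over $A$ functorial for a large class of maps.

\subsection{Frames and coframes}

By functional calculus, a unimodular form $(M,H)$ over $A$ splits as $M_-\perp M_+$, with $H<0$ on $M_-$ and $H>0$ on $M_+$. So the following objects always exist.

\begin{definition}
A \emph{frame} of $(M,H)$ is a linear map $x\colon P\to M$ such that $x^*H<0$ and $H>0$ on $(xP)^\perp$. A \emph{coframe} is a surjection $g\colon M\to P$ such that $H>0$ on $\ker g$ and $H<0$ on $(\ker g)^\perp$. We write $\CoFr(M;P)\subset\Hom(M,P)$ for the space of coframes.
\end{definition}

For a linear map $g\colon M\to P$, let $|g|^2$ be the pullback of a Hilbert structure on $P$. A hermitian pairing $H$ on $M$ is \emph{positive modulo $g$} if $H+c|g|^2>0$ for large $c$. For surjective $g$ this is equivalent to $H>0$ on $\ker g$, as one sees by completing the square.

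\begin{lemma}\label{lem:frames}
\begin{enumerate}
\item If $x$ is a frame and $g$ is a coframe of $(M,H)$, then $gx$ is an isomorphism.
\item Let $H$ be any hermitian pairing on $M$. Let $x\colon P'\to M$ and $g\colon M\to P$ be such that $x^*H<0$, $H$ is positive modulo $g$, and $gx$ is an isomorphism. Then $H$ is unimodular, $x$ is a frame and $g$ is a coframe.
\item The space $\CoFr(M;P)$ is open in $\Hom(M,P)$. For a frame $x\colon P\to M$, the coframes with $gx=1$ form a nonempty convex set.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $x=(u,v)$ with respect to $M=(\ker g)^\perp\perp\ker g$, and give the two summands the Hilbert structures $-H$ and $H$. Then $u^*u-v^*v>0$. So $u$ is split injective, with complement $\ker u^*$. This complement is $H$-orthogonal to $xP$. Hence $H$ is both positive and negative definite on it, and it is zero. Finally $g$ restricts to an isomorphism on $(\ker g)^\perp$.

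(2) We have $M=xP'\oplus\ker g$, and the diagonal blocks of $H$ satisfy $H_{11}<0$ and $H_{22}>0$. The orthogonal complements of the two summands carry the pairings $H_{22}-H_{21}H_{11}^{-1}H_{12}>0$ and $H_{11}-H_{12}H_{22}^{-1}H_{21}<0$.

(3) Choose a frame $x\colon P'\to M$ and write $M=xP'\perp M_+$. By (1) and (2), the coframes are the maps $\gamma\circ(1,z)$ with $\gamma\colon P'\to P$ invertible and $z\colon M_+\to P'$ of norm less than $1$. The norm is taken for the Hilbert structures $H$ and $-x^*H$. Both claims follow.
\end{proof}

For fixed $x$ and $g$, the hypotheses of (2) are open conditions on $H$. A given frame and coframe therefore remain so under small perturbations of $H$. We use this freely.

\subsection{Contractions}

\begin{definition}
A \emph{contraction} $f\colon(M,H)\to(M',H')$ of unimodular forms over $A$ is a linear map such that $f^*H'\leq H$ and $gfx$ is an isomorphism for some frame $x$ of $M$ and some coframe $g$ of $M'$. It is \emph{strict} if $f^*H'<H$.
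\end{definition}

\begin{lemma}\label{lem:contr}
A contraction takes all frames to frames and pulls back all coframes to coframes. Contractions are closed under composition and orthogonal sums.
\end{lemma}

\begin{proof}
Let $x'$ be any frame of $M$ and $g'$ any coframe of $M'$. Clearly $(fx')^*H'<0$. Put $S=|g'f|^2$. For large $c$ we have $T=H+cS\geq f^*(H'+c|g'|^2)\geq0$. As operators,
\[
H^2=(T-cS)^2\leq 2T^2+2c^2S^2\leq c'(T+S)
\]
for some constant $c'$. Since $H$ is invertible, $T+S>0$. So $H$ is positive modulo $g'f$.

By Lemma \ref{lem:frames}(2), whenever $g'fx'$ is invertible, $fx'$ is a frame and $g'f$ is a coframe. In particular $fx$ is a frame. By Lemma \ref{lem:frames}(1), $g'fx$ is then invertible for every $g'$, so $g'f$ is a coframe. Hence $g'fx'$ is invertible for every $x'$. Closure under composition follows, and closure under sums is clear.
\end{proof}

Let $\cT$ be the topologically enriched category of unimodular forms over $A$ and contractions. Let $\cH\simeq\coprod_PBU(P)$ be the topological groupoid of Hilbert modules and unitaries. Its group completion is $k(A)$. We regard both as symmetric monoidal $\infty$-categories. Changing the sign of the inner product defines a symmetric monoidal functor $\iota\colon\cH\to\cT$.

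\begin{lemma}\label{lem:T}
The functor $\iota$ is an equivalence. The inclusion $\cT(M,\iota P)\subset\CoFr(M;P)$ is a weak equivalence for all $M$ and $P$.
\end{lemma}

\begin{proof}
The coframes $\iota P'\to P$ are the isomorphisms. The contractions $\iota P'\to\iota P$ are the isomorphisms $f$ with $f^*f\geq1$. Both spaces deformation retract onto the unitaries by polar decomposition. So $\iota$ is fully faithful, and the second claim holds for $M=\iota P'$.

For $M=M_-\perp M_+$, the inclusion of $M_-$ and the projection onto it are contractions. So are the maps $1\oplus t$ for $0\leq t\leq1$. Hence $M$ is homotopy equivalent to $M_-$ in $\cT$, and $\iota$ is essentially surjective. The second claim follows for all $M$, since both sides are continuous functors of $M$ by Lemma \ref{lem:contr}.
\end{proof}

\begin{definition}
For $R$ bounded and $A=C^*(R)$, the map $\nu\colon\GW(R)\to k(A)$ is the group completion of the base change functor $\cG\to\cT\simeq\cH$.
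\end{definition}

\part{The inertia theorem}\label{part2}

\section{The category of regular forms}\label{sec:regular}

In this section $R\to A$ is any unital $*$-homomorphism with dense image in a $C^*$-algebra. We show that $\cT$ is the classifying space of a discrete category defined over $R$.

\begin{definition}
A form $V$ over $R$ is \emph{regular} if $V_A$ is unimodular. The category $\cD$ has the regular forms as objects. Its morphisms are the split injective isometries $V\to V'$ such that the orthogonal complement of $V_A$ in $V'_A$ is positive definite.
\end{definition}

Equivalently, the morphisms are the split injective isometries which become contractions over $A$.

\begin{remark}\label{rem:23}
Let $V\subset V'\subset V''$ be split inclusions of forms such that $V\to V''$ lies in $\cD$. Then $V'$ is regular and both inclusions lie in $\cD$. Indeed, the complement of $V_A$ in $V'_A$ is a direct summand of its positive definite complement in $V''_A$.
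\end{remark}

\begin{theorem}\label{thm:regular}
Base change induces an equivalence $|\cD|\to\cT$.
\end{theorem}

By Lemma \ref{lem:T} the target is an $\infty$-groupoid, and the fibre over $\iota P$ is
\begin{equation}\label{eq:fibre}
\hocolim_{V\in\cD^\op}\CoFr(V_A;P).
\end{equation}
We prove in three steps that this space is contractible.

\textbf{Step 1.} We show that two categories of strict contractions are contractible.

\textbf{Step 2.} We model the space of coframes by a discrete category of cospans. Here the order relation on forms recovers the topology of $A$.

\textbf{Step 3.} We interchange two homotopy colimits.

\begin{notation}
Let $\cE$ be the category of regular forms and $R$-linear maps which become contractions over $A$. Let $S(V,N)$ be the set of those maps $V\to N$ which become strict contractions. This is a functor $\cD^\op\times\cE\to\mathrm{Set}$. Below, $\eps$ denotes a small positive element of $\DD$, and $\theta$ denotes a fixed positive definite form on the module at hand.
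\end{notation}

We fix $P$ and write it as $pA^n$ for a projection $p$. Any form $X$ on $R^n$ close enough to $1-2p$ is regular and has the inclusion $x\colon P\to X_A$ as a frame. We fix such an $X$.

\subsection{Step 1}

\begin{lemma}\label{lem:DN}
For each $N\in\cE$, the category $\cD_N$ of pairs $(V\in\cD,\ b\in S(V,N))$ is contractible.
\end{lemma}

\begin{proof}
The identity map $(N,h_N+\eps\theta)\to N$ is an object. Call it $(V',b')$. For any object $(V,b)$ put $F=(b,b')\colon V\oplus V'\to N$, and give $V\oplus V'$ the form
\[
q=F^*h_N+\big((h_V-b^*h_N)\perp(h_{V'}-b'^*h_N)\big).
\]
It restricts to $h_V$ and $h_{V'}$, and $q>F^*h_N$. If $g$ is a coframe of $N_A$, then $q$ is positive modulo $gF$. If $y$ is a frame of $V_A$ or of $V'_A$, then $y^*q<0$ and $gFy$ is invertible.

Lemma \ref{lem:frames}(2) now shows that $q$ is regular, that both inclusions lie in $\cD$, and that $F$ is a strict contraction. The construction is functorial in $(V,b)$ by Remark \ref{rem:23}. The natural maps $V\to V\oplus V'\leftarrow V'$ contract $\cD_N$.
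\end{proof}

\begin{lemma}\label{lem:B}
The category $\cB$ of pairs $(N\in\cE,\ a\in S(X,N))$ is contractible.
\end{lemma}

\begin{proof}
It is the increasing union, as $\eps\to0$, of the full subcategories defined by $a^*h_N\leq h_X-\eps\theta$. Each of these has an initial object, the identity map $X\to(X,h_X-\eps\theta)$.
\end{proof}

\subsection{Step 2}

For $(N,a)\in\cB$ put
\[
E(N,a)=\{g\in\CoFr(N_A;P): gax=1\}.
\]
This is a contravariant functor on $\cB$. Its values are contractible by Lemma \ref{lem:frames}(3). For $V\in\cD$, let $\Cosp(V)$ be the category of triples $(N,a,b)$ with $(N,a)\in\cB$ and $b\in S(V,N)$.

\begin{proposition}\label{prop:cosp}
The maps
\[
|\Cosp(V)|\longleftarrow\hocolim_{\Cosp(V)^\op}E\longrightarrow\CoFr(V_A;P),
\]
the second given by $g\mapsto gb$, are weak equivalences, natural in $V\in\cD$.
\end{proposition}

\begin{proof}
Naturality is clear. The first map is an equivalence because $E$ has contractible values.

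Let $Q\subset\Cosp(V)$ be the full subcategory of triples whose underlying module is $X\oplus V$, with $a$ and $b$ the inclusions. It is a preordered set of forms on $X\oplus V$, with an arrow $q\to q'$ exactly when $q\geq q'$. Membership in $Q$ is stable under small perturbations.

We first show that $|Q|\to|\Cosp(V)|$ is an equivalence. Given $(N,a,b)$, put $F=(a,b)\colon X\oplus V\to N$. The comma category of $Q$ over $(N,a,b)$ is $\{q\in Q: q\geq F^*h_N\}$. It contains $F^*h_N+\eps\theta$ for all small $\eps$. This follows from Lemma \ref{lem:frames}(2), applied to frames of $X_A$ and $V_A$ and to $gF$ for a coframe $g$ of $N_A$. The inclusion of any finite subset into the comma category is null-homotopic by the zigzag
\[
q\ \leq\ q+\eps\theta\ \geq\ F^*h_N+\eps\theta .
\]
So the comma category is contractible, and Quillen's Theorem A applies.

It remains to show that $\hocolim_{Q^\op}E\to\CoFr(V_A;P)$ is an equivalence. By Lemmas \ref{lem:frames}(3) and \ref{lem:contr}, each $E(q)$ is an open subset of
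\[
O=\{g_1\in\CoFr(X_A;P): g_1x=1\}\times\CoFr(V_A;P),
\]
and the first factor of $O$ is contractible. By the Seifert--van Kampen theorem \cite[Theorem A.3.1]{HA}, the map $\hocolim_{Q^\op}E\to O$ is an equivalence provided that $Q_g=\{q\in Q:g\in E(q)\}$ is contractible for each $g=(g_1,g_2)\in O$.

By Lemma \ref{lem:frames}(2), $Q_g$ is the set of all $q\in\Lambda(X\oplus V)$ such that
\[
q|_X<h_X,\qquad q|_V<h_V,\qquad q\text{ is positive modulo }g.
\]
Let $q_1,\dots,q_r\in Q_g$, where $r\geq0$. Choose $c$ so large that $h_X+c|g_1|^2$, $h_V+c|g_2|^2$ and all $q_j+c|g|^2$ are positive definite. For small $\eps$, the pairing $\eps\theta-c|g|^2$ over $A$ satisfies the three displayed conditions and lies strictly below every $q_j$. These are open conditions, so by density they hold for some element of $\Lambda(X\oplus V)$. Thus every finite subset of $Q_g$ has a lower bound in $Q_g$, and $Q_g$ is contractible.
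\end{proof}

\subsection{Step 3}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
By Proposition \ref{prop:cosp}, the space \eqref{eq:fibre} is equivalent to
\[
\hocolim_{V\in\cD^\op}\ \hocolim_{(N,a)\in\cB}S(V,N)\ \simeq\ \hocolim_{(N,a)\in\cB}|\cD_N| .
\]
This is contractible by Lemmas \ref{lem:DN} and \ref{lem:B}.
\end{proof}

\section{Unimodular envelopes}\label{sec:env}

From now on $R$ is bounded and $A=C^*(R)$. Over a group ring, unimodular forms are much scarcer than regular ones. We show that they nevertheless carry the same homotopy type, and deduce the inertia theorem.

\subsection{The statement and two lemmas}

\begin{definition}
Let $\cC\subset\cD$ be the full subcategory of unimodular forms. The category $\Env(V)$ of \emph{envelopes} of $V\in\cD$ is the comma category of morphisms $V\to W$ in $\cD$ with $W\in\cC$.
\end{definition}

\begin{theorem}\label{thm:env}
The forms which admit an envelope make up a union of components of $\cD$. For each such form $V$, the category $\Env(V)$ is contractible.
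\end{theorem}

Let $V\to V_1$ and $V\to V_2$ be morphisms of $\cD$, and choose module splittings $V_i=V\oplus J_i$. By Remark \ref{rem:blocks}, the forms on the pushout $V_1\oplus_VV_2$ which extend $h_{V_1}$ and $h_{V_2}$ correspond to sesquilinear pairings $\delta\colon J_1\times J_2\to R$. Over $A$ there is a unique pairing $\delta^\perp$ for which the complements of $V_A$ in $(V_1)_A$ and $(V_2)_A$ are orthogonal to each other. It need not be defined over $R$.

\begin{lemma}\label{lem:amalgam}
There is a form on $V_1\oplus_VV_2$ for which the inclusions of $V_1$ and $V_2$ lie in $\cD$.
\end{lemma}

\begin{proof}
For $\delta=\delta^\perp$ the complement of $V_A$ is an orthogonal sum of two positive definite forms. It stays positive definite for $\delta$ defined over $R$ and close to $\delta^\perp$. Now apply Remark \ref{rem:23}.
\end{proof}

\begin{lemma}\label{lem:absorb}
Let $W\to V$ be a morphism of $\cD$ with $W$ unimodular. For some $r$, the inclusion $W\to W\perp R^r$ extends to a morphism $V\to W\perp R^r$ of $\cD$.
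\end{lemma}

\begin{proof}
We have $V=W\perp J$ with $h_J>0$. Apply Proposition \ref{prop:pos} to $J$.
\end{proof}

\subsection{Contractibility}

\begin{proof}[Proof of Theorem \ref{thm:env}]
Let $V\to V'$ be a morphism of $\cD$. An envelope of $V'$ is also one of $V$. Conversely, if $W$ is an envelope of $V$, the two lemmas give an envelope of $W\oplus_VV'$, and hence of $V'$. This proves the first claim.

We now show by induction on $c\geq-1$ that \emph{all} nonempty categories $\Env(V)$ are $c$-connected. For $c=-1$ there is nothing to prove. Assume the claim for $c$, and fix $V$ with an envelope $V\to W_0$. Put
\[
M_k=W_0\oplus_V\cdots\oplus_VW_0\qquad(k+1\text{ copies}).
\]
Let $\Gamma_k$ be the set of forms $\gamma$ on $M_k$ which restrict to $h_{W_0}$ on each copy and for which $V\to(M_k,\gamma)$ lies in $\cD$. By Remark \ref{rem:23}, restriction makes $\Gamma_\bullet$ a semi-simplicial set, and it makes
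\[
Y_k=\coprod_{\gamma\in\Gamma_k}|\Env(M_k,\gamma)|
\]
a semi-simplicial space. The latter maps to $\Gamma_\bullet$ and is augmented over $|\Env(V)|$.

\smallskip
\emph{(a) The realization $\|\Gamma_\bullet\|$ is contractible.} Write $W_0=V\oplus J$. A $k$-simplex is given by pairings $\delta_{ij}\colon J\times J\to R$ for $0\leq i<j\leq k$, and there is a single vertex. Given a pairing $\delta$, extend a simplex $\gamma$ to a form $\gamma*\delta$ on $M_{k+1}$ by setting $\delta_{i,k+1}=\delta$ for all $i\leq k$.

For $\delta=\delta^\perp$ the complement of $V_A$ would be an orthogonal sum of two positive definite forms. So, for any finite subcomplex, a single $\delta$ defined over $R$ and close to $\delta^\perp$ makes all the forms $\gamma*\delta$ into simplices. The last face of $\gamma*\delta$ is $\gamma$, and the construction commutes with the other faces. Hence the inclusion of the subcomplex extends over its cone.

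\smallskip
\emph{(b) The realization $\|Y_\bullet\|$ is $(c+1)$-connected.} The space $Y_0=|\Env(W_0)|$ is contractible, since this category has an initial object. Each $\Env(M_k,\gamma)$ is nonempty by Lemma \ref{lem:absorb}, and so is $c$-connected by induction. Thus $Y_k\to\Gamma_k$ is $(c+2-k)$-connected for every $k\geq0$. The map of realizations is then $(c+2)$-connected \cite[Lemma 2.4]{ERW}, and (a) gives the claim.

\smallskip
\emph{(c) Every map from a finite complex to $|\Env(V)|$ lifts to $\|Y_\bullet\|$ up to homotopy.} For $W\in\Env(V)$, let $Z_k(W)$ be the set of split injective linear maps $M_k\to W$ under $V$ which are isometric on each copy of $W_0$. The pullback of $h_W$ along such a map lies in $\Gamma_k$ by Remark \ref{rem:23}. Sorting by this pullback gives an equivalence
\[
\|Y_\bullet\|\simeq\hocolim_{W\in\Env(V)}\|Z_\bullet(W)\|
\]
over $|\Env(V)|$.

By Lemmas \ref{lem:amalgam} and \ref{lem:absorb}, for some $r$ there is a split injection $W\oplus_VW_0\to W\perp R^r$ which is the inclusion on $W$ and is isometric on $W_0$. Its restriction to $W_0$ can be appended as a last vertex to every simplex of $Z_\bullet(W)$. So $\|Z_\bullet(W)\|\to\|Z_\bullet(W\perp R^r)\|$ extends over a cone. The same argument applies to each $W\perp R^j$ in place of $W$. Therefore $\hocolim_r\|Z_\bullet(W\perp R^r)\|$ is contractible for every $W$, and the projection
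\[
\hocolim_r\ \hocolim_{W\in\Env(V)}\|Z_\bullet(W\perp R^r)\|\longrightarrow|\Env(V)|
\]
is an equivalence.

A map from a finite complex thus lifts, up to homotopy, to some stage $r$. The functor $W\mapsto W\perp R^r$ induces a map from this stage to $\|Y_\bullet\|$. That map covers a self-map of $|\Env(V)|$ which is homotopic to the identity, by the natural inclusion $W\to W\perp R^r$. This proves (c).

\smallskip
By (b) and (c), every map $S^j\to|\Env(V)|$ with $j\leq c+1$ is null-homotopic. This completes the induction.
\end{proof}

\begin{corollary}\label{cor:unstable}
The map $|\cC|\to\cT\simeq\coprod_PBU(P)$ is an equivalence onto a union of components.
\end{corollary}

\begin{proof}
Combine Theorem \ref{thm:env}, Quillen's Theorem A and Theorem \ref{thm:regular}.
\end{proof}

\subsection{Group completion}

\begin{theorem}[Inertia]\label{thm:inertia}
The spectrum $\GW^+(R)$ is naturally the connective cover of the fibre of $\nu\colon\GW(R)\to k(A)$.
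\end{theorem}

\begin{proof}
Let $\cC^+\subset\cC$ be the full subcategory of positive definite forms. It has the initial object $0$, so it is contractible. Let $N_k\cC$ be the groupoid of chains $W_0\to\cdots\to W_k$ in $\cC$. Then $|N_\bullet\cC|\simeq|\cC|$, and likewise for $\cC^+$. Taking $W_0$ and the successive orthogonal complements gives symmetric monoidal equivalences
\[
N_k\cC\simeq\cG\times\cP^k,\qquad N_k\cC^+\simeq\cP\times\cP^k .
\]
Finite products of $E_\infty$-monoids are also coproducts. Hence $N_k\cC$ is the pushout of $\cG\leftarrow\cP\to N_k\cC^+$ in $E_\infty$-monoids, naturally in $[k]$. Realization and group completion preserve pushouts. We obtain a cofibre sequence of spectra
\[
\GW^+(R)\to\GW(R)\to|\cC|^{\mathrm{gp}},
\]
and $\nu$ factors through its last term.

By Corollary \ref{cor:unstable}, $|\cC|$ is a union of components of $\cH$. It contains the negative parts $A^n$ of the forms $-1_n$, so it is cofinal. By the cofinality theorem \cite[IV.4.11]{We}, the map $|\cC|^{\mathrm{gp}}\to k(A)$ is injective on $\pi_0$ and bijective on higher homotopy groups. The theorem follows.
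\end{proof}

\begin{remark}
The invertibility of $m$ cannot be dropped. The ring $\Z$ is bounded, and $E_8\perp\langle-1\rangle\cong1_8\perp\langle-1\rangle$. Since definite lattices decompose uniquely into indecomposable ones, $[E_8]-[1_8]$ is an element of infinite order in the kernel of $\GW_0^+(\Z)\to\GW_0(\Z)$. But $\Ktop_1(\R)=\Z/2$.
\end{remark}

\part{Group rings}\label{part3}

\section{Complex algebras}\label{sec:complex}

Assembly maps require nonconnective spectra. In this section we extend $\nu$ to negative degrees and compute it there for $\C$. Now $R$ is a bounded complex $*$-algebra, so $A=C^*(R)$ is a complex $C^*$-algebra.

\subsection{The nonconnective extension}
We use three known facts.
\begin{enumerate}
\item There is a spectrum $\bGW(R)$ with connective cover $\GW(R)$, and a natural fibre sequence
\begin{equation}\label{eq:fund}
\Kalg(R)_{hC_2}\to\bGW(R)\to L(R).
\end{equation}
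Here $\Kalg$ is connective algebraic $K$-theory and $L$ is projective $L$-theory. See \cite[Theorem 7.6 and Appendix A]{Sch} and \cite{CDH2}.
\item The transformation $\bGW\to L$ is lax symmetric monoidal, and the products extend the tensor product of forms \cite{CDH4}.
\item The map $L(A)\to L(C(\Delta^k,A))$ is an equivalence \cite[\S3]{LNS}.
\end{enumerate}

\begin{construction}\label{con:nc}
Put $\bGW_{\mathrm{top}}(A)=|\bGW(C(\Delta^\bullet,A))|$, as in \cite[\S10]{Sch}. By (1) and (3), its connective cover is $|\GW(C(\Delta^\bullet,A))|$. This is the group completion of the topological groupoid of unimodular forms over $A$. By functional calculus and polar decomposition, $(P,N)\mapsto P\perp\iota N$ is an equivalence from $\cH\times\cH$ to that groupoid. So the connective cover is a map
\[
k(A)\times k(A)\to\bGW_{\mathrm{top}}(A).
\]
By (2) it is a map of modules over $\mathrm{ku}=k(\C)$, acting through positive definite forms. Its cofibre is bounded above, so it becomes an equivalence when the Bott element $\beta$ is inverted. We define
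\[
\nu\colon\bGW(R)\to\bGW_{\mathrm{top}}(A)[\beta^{-1}]\simeq\Ktop(A)\times\Ktop(A)\xrightarrow{\mathrm{pr}_2}\Ktop(A),
\]
and we let $\bGW^+(R)$ be the fibre of this map.
\end{construction}

This extends the previous map $\nu$, because $\iota N\to P\perp\iota N$ is a symmetric monoidal natural equivalence in $\cT$. Theorem \ref{thm:inertia} therefore says that
\begin{equation}\label{eq:cover}
\GW^+(R)\simeq\tau_{\geq0}\bGW^+(R).
\end{equation}
A unitary which conjugates one $*$-homomorphism to another gives a natural isometry between their base change functors. Hence all these constructions are natural on the $(2,1)$-category of bounded complex $*$-algebras, $*$-homomorphisms and unitary conjugations.

\subsection{The coefficients}

The powers of $2$ below reflect the mismatch between the periodicities of $K$- and $L$-theory found in \cite{LN}.

\begin{proposition}\label{prop:coeff}
For $j\geq1$ we have $\pi_{-2j-1}\bGW^+(\C)\cong\Z/2^{j-1}$. All other negative homotopy groups of $\bGW^+(\C)$ vanish.
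\end{proposition}

\begin{proof}
In negative degrees $\bGW(\C)$ agrees with $L(\C)$, and $L_*(\C)=\Z[w^{\pm1}]$ with $w$ in degree $-2$. Put $s=\langle-1\rangle$. The homotopy ring of $\bGW_{\mathrm{top}}(\C)[\beta^{-1}]$ is $\Z[\beta^{\pm1},s]/(s^2-1)$, and $\nu$ takes the coefficient of $s$. Since $sw=-w$, the image of $w$ is $e\beta^{-1}(s-1)$ for some integer $e$. It follows that $\nu(w^j)=e^j(-2)^{j-1}\beta^{-j}$. As $\nu$ is onto in degree $0$, it remains to show that $e=\pm1$.

The assembly maps for $\Z^2$ in $\Kalg$, $L$ and $\Ktop$ are equivalences, by the theorems of Bass--Heller--Swan, Shaneson--Ranicki and Bott. By \eqref{eq:fund} so is the one for $\bGW$. Hence $\pi_{-2}\bGW(\C)\to\pi_{-2}\KU$ is a direct summand of $\nu\colon\GW_0(\C[\Z^2])\to \KU^0(T^2)$. We show that this last map is onto.

Write $z_j=\exp(it_j)$ for the two generators, and put
\[
h=\begin{pmatrix}\sin t_1&c\\ \bar c&\sin t_2\end{pmatrix},\qquad c=\tfrac12(1+z_1+z_2-z_1z_2).
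\]
Then $|c|^2=1+\sin t_1\sin t_2$. So $\det h=-1$, and $h$ is unimodular. Its negative eigenline defines a map $T^2\to\C P^1$, which takes the value $[0:1]$ only at $(z_1,z_2)=(i,-i)$. There the partial derivatives of $c$ are $-(1+i)/2$ and $(1-i)/2$, which are independent over $\R$. So the map has degree $\pm1$, and $\nu(h)$ and $\nu\langle-1\rangle$ generate $\KU^0(T^2)$.
\end{proof}

\subsection{Inverting $2$}

The following consequence of the inertia theorem needs no assumption on assembly maps. For group rings, condition (2) is the complex, maximal version of the completion conjecture considered in \cite{LN}.

\begin{corollary}
For a bounded complex $*$-algebra $R$ the following are equivalent.
\begin{enumerate}
\item The forgetful map $\GW_n^+(R)[\frac12]\to\Kalg_n(R)[\frac12]^{C_2}$ is bijective for all $n\geq0$.
\item The map $L_n(R)[\frac12]\to L_n(C^*(R))[\frac12]$ is bijective for all $n$.
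\end{enumerate}
\end{corollary}

\begin{proof}
Invert $2$ throughout. By \eqref{eq:fund}, the eigenspaces of $s$ give a splitting $\GW_n(R)=\Kalg_n(R)^{C_2}\oplus L_n(R)$, whose first projection is the forgetful map. In the same way, for $n\geq0$ the group $L_n(A)$ is the $(-1)$-eigenspace of $s$ on $\pi_n\bGW_{\mathrm{top}}(A)=\Ktop_n(A)^2$. Since $s$ swaps the factors, $\nu$ maps this eigenspace isomorphically onto $\Ktop_n(A)$. The sequence of Theorem \ref{A} becomes
\[
\cdots\to L_{n+1}(A)\to\GW_n^+(R)\to\Kalg_n(R)^{C_2}\oplus L_n(R)\to L_n(A)\to\cdots,
\]
where $L_n(R)\to L_n(A)$ is the map in (2). So (2) implies (1), and (1) implies (2) for $n\geq1$. Periodicity of $L$-theory gives the remaining degrees.
\end{proof}

\section{Assembly maps and property (T)}\label{sec:groups}

We now apply the inertia theorem to group rings.

\subsection{Unitary Whitehead groups}

Let $E$ be one of the functors of Section \ref{sec:complex}. Then $H\mapsto E(\C[H])$ is a functor on groups, homomorphisms and conjugations. It therefore defines a functor on the orbit category of any group $G$. For a family $\cF$ of subgroups we have the assembly map \cite{DL}
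\[
\hocolim_{G/H,\ H\in\cF}E(\C[H])\longrightarrow E(\C[G]),
\]
whose cofibre we denote by $\Cof_\cF(E)$. For the trivial family the source is $BG_+\wedge E(\C)$. We put $\Wh_n^+(G;\cF)=\pi_n\Cof_\cF(\GW^+)$.

\begin{definition}
The pair $(G,\cF)$ \emph{satisfies} (FJ) if the assembly maps for $\Kalg$ and $L$ are equivalences.
\end{definition}

\begin{remark}
Suppose that $G$ satisfies the Farrell--Jones conjecture in $K$- and $L$-theory with coefficients in $\C$. Then (FJ) holds for the family of virtually cyclic subgroups. Indeed, the complex group rings of these subgroups are regular. So their negative $K$-groups vanish, as do those of $\C[G]$, and decorations play no role. If $G$ is torsion-free, then (FJ) also holds for the trivial family \cite{LR}.

The conjecture is known, for example, for hyperbolic groups \cite{BLR,BL} and for subgroups of $GL_r(\Z)$ \cite{BLRR}. For $E=\Ktop\circ C^*$, the families of finite and of virtually cyclic subgroups give the same assembly map \cite{LR}. This is the maximal Baum--Connes map; see \cite{Kr} for the comparison with the analytic definition.
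\end{remark}

\begin{theorem}\label{thm:assembly}
If $(G,\cF)$ satisfies (FJ), then
\[
\Cof_\cF(\bGW^+)\simeq\Sigma^{-1}\Cof_\cF(\Ktop\circ C^*).
\]
If in addition the classifying space $E_\cF G$ has a model of dimension $d$, then
\[
\Wh_n^+(G;\cF)\cong\pi_{n+1}\Cof_\cF(\Ktop\circ C^*)
\]
for $n>d$. For the trivial family this holds for $n\geq\max(0,d-3)$.
\end{theorem}

\begin{proof}
By \eqref{eq:fund} we have $\Cof_\cF(\bGW)=0$, since homotopy orbits commute with colimits. This gives the first claim.

By \eqref{eq:cover} there is a cofibre sequence
\[
\Cof_\cF(\GW^+)\to\Cof_\cF(\bGW^+)\to\Cof_\cF(\tau_{<0}\bGW^+).
\]
Suppose that $\tau_{<0}\bGW^+(\C[H])$ is concentrated in degrees $\leq-\ell$ for all $H\in\cF$. The source of the assembly map for $\tau_{<0}\bGW^+$ is then concentrated in degrees $\leq d-\ell$, by the skeletal filtration of $E_\cF G$. So the last term above has no homotopy in degrees $n\geq\max(0,d-\ell+2)$, and the first map is bijective in these degrees. We can always take $\ell=1$. For the trivial family we can take $\ell=5$, by Proposition \ref{prop:coeff}.
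\end{proof}

\begin{corollary}\label{cor:BC}
Theorem \ref{C} holds.
\end{corollary}

\begin{proof}
The group $G$ is torsion-free, so Theorem \ref{thm:assembly} applies to the trivial family. The group $\pi_{n+1}\Cof(\Ktop\circ C^*)$ is an extension of $\ker\mu_n$ by $\coker\mu_{n+1}$. It is $2$-periodic in $n$ by Bott periodicity.
\end{proof}

\begin{example}
Let $G$ be a countable, torsion-free, a-T-menable group satisfying the Farrell--Jones conjecture. Then $\mu_*$ is an isomorphism \cite{HK}. Theorem \ref{thm:assembly} gives $\GW_n^+(\C[G])\cong H_n(BG;\bGW^+(\C))$ for all $n\geq0$. For a free group or an orientable surface group, for instance, $U_\infty(\C[G])^{\ab}=U(1)\times G^{\ab}$.
\end{example}

\subsection{Kazhdan projections}

\begin{theorem}\label{thm:T}
Let $G$ satisfy (FJ) for the trivial family, and let $n\geq1$ be odd. Put $X_n=\ker(\GW^+_n(\C[G])\to\GW_n(\C[G]))$.
\begin{enumerate}
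\item If $G$ contains an infinite subgroup with property (T), then $X_n$ contains an element of infinite order.
\item If $G$ is infinite, residually finite and has property (T), then $X_n$ has infinite rank.
\end{enumerate}
Moreover $X_1$ injects into $\Wh_1^+(G)$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:inertia}, $X_n$ is the cokernel of $\nu\colon\GW_{n+1}(\C[G])\to\Ktop_{n+1}(C^*G)$. The assembly map for $\bGW$ is an equivalence, so the image of $\nu$ lies in the image of $\mu_{n+1}$. Hence $X_n$ surjects onto $\coker\mu_{n+1}\cong\coker\mu_0$. It is well known that Kazhdan projections contribute to this cokernel. We recall the argument, using the method of \cite{CM}.

Let $r,\tau\colon\Ktop_0(C^*G)\to\R$ be induced by the trivial representation and by the canonical trace. Embed $G$ in an acyclic group $G'$ \cite{BDH}. Both functionals factor through the corresponding ones for $G'$, and the image of the assembly map of $G'$ is generated by the unit. So $r=\tau$ on the image of $\mu_0$.

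For a normal subgroup $N$ of finite index, let $r_N$ be the rank in the representation $\ell^2(G/N)$. It factors through $\Ktop_0(C^*(G/N))$, and $\KU_0(B(G/N))$ is rationally generated by a point. So $r_N=[G:N]\,r$ on the image of $\mu_0$. Hence
\[
\lambda_N=r_N-[G:N]\,\tau
\]
is defined on $\coker\mu_0$.

A subgroup $H$ with property (T) has a Kazhdan projection in $C^*H$ \cite{AW}. Its image $p_H\in C^*G$ acts in each unitary representation as the projection onto the $H$-invariant vectors. If $H$ is infinite, then $\tau(p_H)=0$, and so $\lambda_G(p_H)=1$. This proves (1).

For (2), choose a strictly decreasing chain $N_1\supset N_2\supset\cdots$ of normal subgroups of finite indices $k_1<k_2<\cdots$. Each is infinite and has property (T). We find
\[
\lambda_{N_i}(p_{N_j})=\dim\ell^2(G/N_i)^{N_j}=k_{\min(i,j)}.
\]
The leading minors of this matrix are $k_1(k_2-k_1)\cdots(k_j-k_{j-1})\neq0$. So the classes of the $p_{N_j}$ are linearly independent in $\coker\mu_0$.

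Finally, $X_1$ maps to zero in $\Kalg_1(\C[G])$. The group $U(1)\times G^{\ab}$ injects there, as the determinant over $\C[G^{\ab}]$ shows. So the two subgroups of $\GW_1^+(\C[G])$ meet trivially.
\end{proof}

\part{Appendix}
\appendix

\section{The Positivstellensatz}\label{app}

We prove Proposition \ref{prop:pos} by the usual separation argument, arranged so that only $m$ needs to be invertible.

\begin{proof}[Proof of Proposition \ref{prop:pos}]
After adding a positive definite form on a complementary module, we may assume that $V=(R^n,h)$. Write $\Sigma=\Sigma(R^n)$ and $\Lambda=\Lambda(R^n)$, regarded as sets of matrices, and write $t$ for $t\cdot1_n$. It suffices to show that $h-m^{-2j}\in\Sigma$ for some $j$. Indeed, if this matrix is $f^*f$, then $(m^{-j},f)$ is a split injective isometry.

We first note that for each $y\in\Lambda$ there is an integer $N$ with $N-y\in\Sigma$. It is enough to check this for $y=a^*a$, where $a=\sum a_ie_i$ is a row and the $e_i$ are the standard rows. Here it follows from boundedness and the identity
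\[
n\sum_i(a_ie_i)^*(a_ie_i)-a^*a=\sum_{i<j}(a_ie_i-a_je_j)^*(a_ie_i-a_je_j).
\]
If $-1\in\Sigma$, it follows that $\Sigma=\Lambda$, and we are done. Otherwise no negative element of $\DD$ lies in $\Sigma$. Then
\[
p(y)=\inf\{t\in\DD:t-y\in\Sigma\}
\]
is a finite, subadditive function on $\Lambda$ with $p(\pm1)=\pm1$. We have $p(m^jy)=m^jp(y)$, and together with subadditivity this gives $p(ky)=kp(y)$ for all integers $k\geq1$. So $p$ induces a sublinear function on $\Lambda\otimes\Q$.

By the Hahn--Banach theorem there is an additive map $\omega\colon\Lambda\to\R$ with $\omega\leq p$ and $\omega(-h)=p(-h)$. The inequality gives $\omega(1)=1$ and $\omega(\Sigma)\geq0$.

On the left $R$-module of rows put $\langle\xi,\eta\rangle=\frac12\omega(\xi^*\eta+\eta^*\xi)$, which is defined by Remark \ref{rem:blocks}. This pairing is symmetric, $\DD$-bilinear and positive semidefinite. Since $\DD$ is dense in $\R$, the Hausdorff completion is a real Hilbert space. We have $\langle a\xi,\eta\rangle=\langle\xi,a^*\eta\rangle$, and $\|a\xi\|^2\leq N\|\xi\|^2$ whenever $N-a^*a\in\Sigma(R)$. So $R$ acts by a $*$-representation, which extends to $A$.

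The vector $v=(e_1,\dots,e_n)$ in the $n$-th power of this Hilbert space has norm $1$, and $\langle v,hv\rangle=\omega(h)$. Since $h>0$ over $A$, we get $p(-h)=-\omega(h)<0$. Thus $h-t\in\Sigma$ for some positive $t\in\DD$, and $h-m^{-2j}\in\Sigma$ for large $j$.
\end{proof}

\end{document}
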